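\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\Tb}{T_{\mathrm{bif}}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{mainth}{Theorem}
\newtheorem*{maincoro}{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Absolute continuity of the bifurcation measure]{Absolute continuity of the bifurcation measure in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k\ge2$ and every large $d$, we exhibit an open set of holomorphic endomorphisms of $\P^k$ of degree $d$ over which the bifurcation measure of the moduli space is equivalent to the Lebesgue measure. The Fubini--Study volume of this set tends to $1$ as $d\to\infty$. For every holomorphic family in this set, the sum of the Lyapunov exponents has locally integrable second derivatives, and all the powers of the bifurcation current are absolutely continuous. This is opposite to the case of $\P^1$, where the bifurcation measure is singular.
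\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to determine the measure class of the bifurcation measure for most holomorphic endomorphisms of $\P^k$ of large degree, when $k\ge2$. Bifurcations are governed by the sum $L$ of the Lyapunov exponents of the maximal entropy measure \cite{BB,BBD}. Bianchi and Okuyama \cite{BO} computed the asymptotics of $L$ along degenerations to quadratic H\'enon maps, and deduced that those maps are limits of bifurcations. The bifurcation locus can have interior points \cite{BiT,Duj,Taf,Bie}, and Gauthier, Taflin and Vigny \cite{GTV} proved that the support of the bifurcation measure has non-empty interior in the moduli space (see \cite{AB} for skew products).

These results locate the supports of the bifurcation currents, but do not compare the currents with the Lebesgue measure. For $k=1$, the comparison is understood. Following work of Gauthier \cite{Gau}, Bianchi and He \cite{BH} recently proved that the bifurcation measure is singular, both on the moduli space and on each of its algebraic subvarieties not contained in the flexible Latt\`es locus. They report that Ji and Xie obtained this independently. In the phase space, the analogous rigidity holds in every dimension: only Latt\`es maps have an absolutely continuous maximal entropy measure \cite{Zd,BD}. We show that in the parameter space it fails as soon as $k\ge2$, and that absolute continuity is then the typical behaviour in large degree.

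We now set up the notation. Fix $k\ge2$, and let $\Hol_d(\P^k)$ be the space of holomorphic endomorphisms of degree $d$. Let $\omega$ be the Fubini--Study form of mass one, and let $\bF$ be the manifold of pairs $(y,H)$, where $H\subset\P^k$ is a hyperplane and $y\in H$. We fix small constants $0<\varepsilon<\gamma\le1/100$ depending only on $k$, choosing first $\gamma$ and then $\varepsilon$. \emph{Throughout, $d$ is large in terms of $k$}, and
\[
\Delta:=\sqrt d,\qquad K:=d^{\varepsilon}.
\]
A \emph{unitary chart} is the image of the standard affine chart under an element of $U(k+1)$. Unless otherwise stated, the derivatives of $f$ at $x$ are read in unitary charts centred at $x$ and $f(x)$.

Let $F$ be a homogeneous lift of $f\in\Hol_d(\P^k)$, and $\|F\|_\infty$ its maximum on the unit sphere. For $x=[X]$ with $\|X\|=1$, set $\tau(x):=\|F(X)\|/\|F\|_\infty$. In a unitary chart we have $\|F(1,\zeta/\Delta)\|\le\|F\|_\infty e^{|\zeta|^2/2}$. Cauchy's estimates thus give $C_0=C_0(k)\ge1$ such that
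\begin{equation}\label{eq:cauchy}
\|D^jf(x)\|\le\bigl(C_0\Delta/\tau(x)\bigr)^j\quad(j=1,2,3).
\end{equation}
We measure the distortion of $f$ at $x$ by
\[
\sigma(x):=\max\bigl\{C_0/\tau(x),\ \Delta\|Df(x)^{-1}\|\bigr\}\in[1,+\infty].
\]
A \emph{flag} at $y$ is a pair $(e,u)$ of a covector and a vector at $y$ with $e(u)=0$. For a non-critical point $x$ and a flag at $f(x)$, set
\[
\kappa_f(x;e,u):=e\bigl(D^2f(x)(Df(x)^{-1}u,Df(x)^{-1}u)\bigr).
\]
This records how $f$ bends a line. It takes the same value in all affine charts, because changes of such charts preserve lines and $e(u)=0$. Finally, a critical point $x$ is a \emph{fold} if $\tau(x)>1/K$ and $|\partial_u\Jac f(x)|>\Delta^{k+1}/K$ for some unit vector $u\in\ker Df(x)$. The image of $Df(x)$ is then tangent to a unique hyperplane $H(x)\ni f(x)$.

Let $\Omega_d$ be the set of $f\in\Hol_d(\P^k)$ with the following properties.
\begin{itemize}
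\item[(A)] $d^{-k}\int_{\P^k}\tau^{-1}f^*\omega^k<K$.
\item[(B)] For every $y\in\P^k$, every flag at $y$ with $|e|=|u|=1$, and every $c\in\C$, fewer than $d^{k-1/4}$ points $x\in f^{-1}(y)$ satisfy both $\sigma(x)\le d^\gamma$ and $|\kappa_f(x;e,u)-c|\le d^{-1/4}$.
\item[(C)] Every closed disk of radius $1/\Delta$ in a projective line contains a point where $\sigma<K$.
\item[(D)] For every $(y,H)\in\bF$, there is a fold $x$ such that $\dist(f(x),y)<\Delta^{-1.1}$ and $\dist(H(x),H)<\Delta^{-0.55}$.
\end{itemize}
These conditions involve no iterate of $f$. They are open by compactness; for (B), note that the points counted are uniformly separated.

\subsection{Absolute continuity of the bifurcation currents}
For a holomorphic family $(f_\lambda)_{\lambda\in\Lambda}$ over a complex manifold of dimension $N$, the function $L(\lambda):=L(f_\lambda)$ is continuous and plurisubharmonic. The bifurcation current is $\Tb:=dd^cL$, and the bifurcation measure is the Bedford--Taylor power $\Tb^N$.

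\begin{mainth}\label{th:ac}
For every holomorphic family in $\Omega_d$, the following hold.

$($i$)$ We have $L\in W^{2,q}_{\mathrm{loc}}(\Lambda)$ for some $q=q(k)>1$. In particular, $\Tb$ is a $(1,1)$-form $\Theta$ with $L^q_{\mathrm{loc}}$ coefficients.

$($ii$)$ For $1\le p\le N$, the current $\Tb^p$ has $L^1_{\mathrm{loc}}$ coefficients and equals the pointwise power $\Theta^p$.
\end{mainth}

The role of the dimension can be seen as follows. For $k=1$, the current $\Tb$ looks at small scales like the maximal entropy measure. For $k\ge2$, it looks like a projection of that measure along a postcritical hypersurface, and a singular measure can have absolutely continuous projections. For related results on all the projections of self-conformal and self-similar measures, see Algom--Rodriguez Hertz--Wang \cite{ARW} and Jin--Sahlsten \cite{JS}. Our maps are neither conformal nor hyperbolic. Moreover, (ii) is not a formal consequence of (i).

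\subsection{Non-degeneracy}
We call $v\in T_\lambda\Lambda$ \emph{trivial} if $\partial_vf_\lambda$ is tangent to the conjugacy class of $f_\lambda$.

\begin{mainth}\label{th:pos}
For every holomorphic family in $\Omega_d$ and Lebesgue almost every $\lambda$, the kernel of $\Theta(\lambda)$ is exactly the space of trivial vectors.
\end{mainth}

\subsection{The moduli space}
The $L^2$ norm of lifts on the unit sphere defines a Fubini--Study probability measure on $\Hol_d(\P^k)$, also known as the Kostlan measure.

\begin{mainth}\label{th:vol}
The measure of $\Omega_d$ tends to $1$ as $d\to\infty$.
\end{mainth}

The moduli space $\mathcal M_d^k=\Hol_d(\P^k)/\mathrm{PGL}_{k+1}(\C)$ is a geometric quotient, and the stabilizers are finite \cite{Lev}. Let $\mathcal U_d$ be the image of $\Omega_d$ in it. This set is open, and is non-empty by Theorem \ref{th:vol}.

\begin{maincoro}
On $\mathcal U_d$, the bifurcation measure $(dd^cL)^{\dim\mathcal M_d^k}$ and the Lebesgue measure have the same null sets. The same holds for $(dd^cL|_Y)^{\dim Y}$ on every complex submanifold $Y\subset\mathcal U_d$ of positive dimension.
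\end{maincoro}

Indeed, a local slice transverse to a conjugacy class is finite over an open subset of $\mathcal M_d^k$. So, locally and off a proper analytic subset, $Y$ lifts to holomorphic families in $\Omega_d$ with no non-zero trivial vector. Theorems \ref{th:ac} and \ref{th:pos} apply to these families, and neither measure charges proper analytic subsets. Our method gives no information in small degrees.

\subsection{Organization of the article}
Section \ref{sec:key} shows that the curvatures created by the different branches of $f^\ell$ do not concentrate. This plays the role of Dolgopyat's non-integrability condition \cite{Dol}. Theorem \ref{th:ac} is proved in Section \ref{sec:ac}, where we pass from transversality to regularity in the spirit of Tsujii \cite{Tsu} and of velocity averaging \cite{GLPS}. Theorem \ref{th:pos} is proved in Section \ref{sec:pos}, starting from a blender-type construction (compare \cite{Duj}). Theorem \ref{th:vol} is proved in Section \ref{sec:vol}.

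The letter $A$ denotes exponents that may change from line to line. They depend on $k$, but not on the choice of $\gamma$ and $\varepsilon$. We write $a\lesssim b$ for $a\le K^Ab$.

\section{A key lemma}\label{sec:key}

For $f\in\Omega_d$ and $\ell\ge1$, set
\[
\rho_\ell:=d^{-k\ell}|\Jac f^\ell|^2,\qquad
\mu_\ell:=\rho_\ell\,\omega^k=d^{-k\ell}(f^\ell)^*\omega^k,\qquad
\sigma_\ell:=\prod_{i=0}^{\ell-1}\sigma\circ f^i .
\]
Then $\mu_\ell$ is a probability measure and $\rho_\ell\le\sigma_\ell^{2k}$. We also set $\eta:=\gamma/(2k)$.

\begin{lemma}\label{lem:key}
$($i$)$ We have $\tau\ge d^{-k-1}$ and $\int\sigma_\ell^{1/(2k+2)}d\mu_\ell\le K^\ell$.

$($ii$)$ Let $\ell$ be a multiple of $4$, let $(e,u)$ be a flag at $y$ with $|e|=|u|=1$, and let $c\in\C$. Then at most $2^\ell d^{(k-1/16)\ell}$ points $z\in f^{-\ell}(y)$ satisfy
\[
\sigma_\ell(z)\le d^{\eta\ell}\quad\text{and}\quad|\kappa_{f^\ell}(z;e,u)-c|\le d^{-\ell/3}.
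\]
\end{lemma}

\begin{proof}
(i) Normalize $\|F\|_\infty=1$. The function $Y\mapsto\sum_{F(X)=Y}\|X\|^d$, with multiplicities, is plurisubharmonic on $\C^{k+1}$ and homogeneous of degree one. On the unit sphere it equals $d\sum_{f(x)=y}\tau(x)^{-1}$. By the submean inequality, its maximum on the sphere is at most $C=C(k)$ times its mean. So (A) gives
\[
d^{-k}\sum_{f(x)=y}\tau(x)^{-1}\le CK\quad\text{for every }y.
\]
This yields the bound on $\tau$ and, by iteration, $\int\prod_{i<\ell}(\tau\circ f^i)^{-1}d\mu_\ell\le(CK)^\ell$.

The singular values of $Df/\Delta$ are at most $C_0/\tau$ and have product $\rho_1^{1/2}$. Hence $\sigma\le(C_0/\tau)^{k+1}\rho_1^{-1/2}$. With $s=1/(2k+2)$, the Cauchy--Schwarz inequality gives
\[
\int\sigma_\ell^s\,d\mu_\ell\le(C_0CK)^{\ell/2}\Bigl(\int\rho_\ell^{1-s}\omega^k\Bigr)^{1/2}\le K^\ell .
\]

(ii) Take such a point $z$ and set $z_i:=f^{\ell-i}(z)$, so that $z_0=y$. Pull the flag back to $z_i$ by $e_i:=e\circ Df^i(z_i)$ and $u_i:=Df^i(z_i)^{-1}u$, and set $a_i:=|e_i||u_i|^2$. The chain rule gives
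\[
\kappa_{f^\ell}(z;e,u)=\sum_{i=1}^\ell t_i,\qquad t_i:=\kappa_f(z_i;e_{i-1},u_{i-1}).
\]
By \eqref{eq:cauchy}, we have $|t_i|\le\sigma(z_i)^4a_{i-1}$ and $\sigma(z_i)^{-3}\le\Delta a_i/a_{i-1}\le\sigma(z_i)^3$.

Call $i$ \emph{good} if $\sigma(z_i)\cdots\sigma(z_j)\le d^{\gamma(j-i+1)}$ for all $j\in[i,\ell]$. The other indices are covered by disjoint intervals on which this inequality fails, so there are at most $\eta\ell/\gamma\le\ell/4$ of them. Hence at least $\ell/4$ indices $i\le\ell/2$ are good. For each of them,
\[
\sum_{j>i}|t_j|\le a_{i-1}\sum_{j>i}\Delta^{i-j}d^{4\gamma(j-i+1)}\le\tfrac12d^{-1/4}a_{i-1},
\qquad a_{i-1}\ge d^{1/2-\ell/4-3\eta\ell}\ge d^{1/2-\ell/3}.
\]
It follows that $\sigma(z_i)\le d^\gamma$ and $|t_i-(c-\sum_{j<i}t_j)|\le d^{-1/4}a_{i-1}$. Once $z_0,\dots,z_{i-1}$ are known, (B) leaves fewer than $d^{k-1/4}$ choices for $z_i$. Every other index allows at most $d^k$ choices, and there are at most $2^\ell$ possible sets of good indices.
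\end{proof}

\section{Proof of Theorem \ref{th:ac}}\label{sec:ac}

The statement is local. We let $\bB$ be the unit ball of $\C^N$, assume that $\Lambda$ is a ball containing $\overline{3\bB}$, and choose lifts $F_\lambda$ depending holomorphically on $\lambda$. In this section, constants $C$ may depend on the family, hence on $d$ and $N$. By \eqref{eq:cauchy} and Lemma \ref{lem:key}(i), the $2$-jet of $f_\lambda^\ell$ at $z$ and its first derivatives in $(\lambda,z)$ are bounded by $Cd^{A\ell}$.

\subsection*{Postcritical hypersurfaces}
Let $\mathcal C\subset\Lambda\times\P^k$ be the critical divisor, with fibres $\mathcal C_\lambda$. For $(\lambda,x)\in\mathcal C$ and $n\ge1$, set $y_n:=f_\lambda^n(x)$. Since $F_\lambda^n$ is finite, $DF_\lambda^n$ has rank exactly $k$ over a generic point of each component of $\mathcal C_\lambda$. Its image defines a hyperplane $H_n\ni y_n$, which is tangent to $f_\lambda^n(\mathcal C_\lambda)$.

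Each estimate below involves finitely many $n$. We work on a resolution $\mathcal X$ of $\mathcal C$, with components repeated according to multiplicity, on which these meromorphic maps $H_n$ are holomorphic. For almost every $\lambda$, the fibre $\mathcal X_\lambda$ is a resolution of $\mathcal C_\lambda$. Forms on $\Lambda$ are pulled back to $\mathcal X$ without change of notation.

For $v\in\C^N$, let $s_n(v)$ be the class of $\partial_vf_\lambda^n(x)$ in the normal line $T_{y_n}\P^k/T_{y_n}H_n$. It is a holomorphic section of a Hermitian line bundle with Chern form $y_n^*\omega+H_n^*\omega$, where $\omega$ also denotes the Fubini--Study form of the dual space. Let $\Theta_n$ be the direct image of $d^{-kn}y_n^*\omega^k$ on $\Lambda$. The motion of the critical point contributes to $dy_n$ only vectors tangent to $H_n$. Hence $\Theta_n$ is the form given almost everywhere by
\begin{equation}\label{eq:theta}
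\Theta_n(\lambda)(v)=c_k\,d^{-kn}\int_{\mathcal C_\lambda}|s_n(v)|^2\,y_n^*\omega^{k-1},
\end{equation}
with a constant $c_k>0$. Since $\int_{\mathcal C_\lambda}y_n^*\omega^{k-1}\le Cd^{(k-1)n}$, we get $\|\Theta_n\|_\infty\le Cd^{An}$.

Let $\hat f(\lambda,x):=(\lambda,f_\lambda(x))$, and write $d^{-1}\hat f^*\omega-\omega=dd^cg_0$ with $g_0$ smooth. Then
\[
d^{-k}\hat f^*\omega^k-\omega^k=dd^c\Bigl(g_0\sum_{i<k}(d^{-1}\hat f^*\omega)^i\wedge\omega^{k-1-i}\Bigr).
\]
Pull this back by $\hat f^j$, and either integrate over the $\mathcal C_\lambda$ or restrict to a fixed parameter. Computing masses in cohomology, we obtain
\begin{equation}\label{eq:potential}
\Theta_{j+1}-\Theta_j=dd^c\psi_j\ \text{ with }|\psi_j|\le Cd^{-j},\qquad
\Bigl|\int h\,d(\mu_{j+1}-\mu_j)\Bigr|\le Cd^{-j}\|h\|_{C^2}.
\end{equation}
By Bassanelli--Berteloot \cite{BB}, $\Tb$ is the direct image of $[\mathcal C]\wedge\hat T^k$, where $\hat T=\lim d^{-n}(\hat f^n)^*\omega$. Therefore $\Theta_n\to\Tb$, with locally uniform convergence of continuous potentials.

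We shall prove that the convergence holds in total variation against every positive closed form. Write $\|S\|_B$ for the mass of $S$ on $B$.

\begin{proposition}\label{prop:tv}
There is $c_0\in(0,1)$, depending only on $k$ and $\gamma$, such that for every positive closed $(N-1,N-1)$-form $S$ with bounded coefficients on $2\bB$,
\[
\int_{\bB}\bigl|(\Theta_{n+1}-\Theta_n)\wedge S\bigr|\le Cd^{-c_0n}\|S\|_{2\bB},
\]
where $C$ is independent of $n$ and $S$.
\end{proposition}

Let us deduce Theorem \ref{th:ac}. Constant forms $S$ give $\|\Theta_{n+1}-\Theta_n\|_{L^1(\bB)}\le Cd^{-c_0n}$. Interpolating with $\|\Theta_n\|_\infty\le Cd^{An}$, we see that $\Theta_n$ converges in $L^q$ for some $q=q(k)>1$. Then (i) follows from the Calder\'on--Zygmund estimate. We also obtain
\begin{equation}\label{eq:ae}
|\Theta_n(\lambda)-\Theta(\lambda)|=O_\lambda(d^{-c_0n/2})\quad\text{for almost every }\lambda.
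\end{equation}
Next let $\Phi$ be a constant strongly positive $(N-p,N-p)$-form, and take
\[
S=\sum_{i<p}\Theta_{n+1}^i\wedge\Theta_n^{p-1-i}\wedge\Phi .
\]
For forms with bounded coefficients, pointwise products agree with Bedford--Taylor products, by regularization. The Chern--Levine--Nirenberg inequality bounds $\|S\|_{2\bB}$ uniformly in $n$. So $\Theta_n^p\wedge\Phi$ converges in $L^1(\bB)$. Its limit is $\Theta^p\wedge\Phi$ by \eqref{eq:ae}, and is $\Tb^p\wedge\Phi$ by the uniform convergence of potentials \cite{BT}. This proves (ii).

\subsection*{Localization}
We turn to Proposition \ref{prop:tv}. By regularization, we may assume that $S$ is smooth. Let $n$ be large and $r:=d^{-n/4}$. Take a ball $B=B(\lambda_0,r)\subset\frac32\bB$ and $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$ and $|\nabla^2\chi|\le Cr^{-2}$. Define measures on $\mathcal X$ by
\[
m_j:=d^{-kj}\chi\,y_j^*\omega^k\wedge S,\qquad\text{and set}\quad M:=\|S\|_B+\|m_n\|.
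\]
Norms of measures are total variations. The symbols $f,\rho_\ell,\mu_\ell,\sigma_\ell$ now refer to $f_{\lambda_0}$.

Choose vectors $v_i=v_i(\lambda)$ such that $\sqrt{-1}\,\alpha\wedge\bar\alpha\wedge S=\sum_i|\alpha(v_i)|^2d\lambda$ for all $(1,0)$-forms $\alpha$. Almost everywhere on $\mathcal X$, wedging a $(k,k)$-form with $S$ amounts to summing its restrictions to the spaces $E_i:=(d\lambda)^{-1}(\C v_i)$. In particular, up to a constant factor,
\begin{equation}\label{eq:disint}
m_j=d^{-kj}\chi\,w_j\,(y_j^*\omega^{k-1})|_{\mathcal X_\lambda}\otimes d\lambda,\qquad w_j:=\sum_i|s_j(v_i)|^2 .
\end{equation}
On $\mathcal X_\lambda$ we take gradients with respect to $y_j^*\omega$, which is a metric almost everywhere. We let $\II_j$ be the norm of $dH_j|_{\mathcal X_\lambda}$. It is comparable to the norm of the second fundamental form of $f_\lambda^j(\mathcal C_\lambda)$. Below, $b>0$ is a small constant depending only on $k$.

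\begin{claim}\label{cl:mass}
If $|j-n|\le bn$ and $1\le\ell\le bn$, then $\|m_j\|\le CM$ and
\begin{gather}
\bigl\|(y_j)_*m_j-\|m_j\|\,\omega^k\bigr\|\le Cd^{-n/4}M,\label{eq:a}\\
\|m_{j+\ell}-\rho_\ell(y_j)\,m_j\|\le Cd^{-n/8}M,\label{eq:b}\\
d^{-kj}\int\chi\,H_j^*\omega\wedge y_j^*\omega^{k-1}\wedge S\le CM,\label{eq:c}\\
\int\bigl(\II_j^2+|\nabla\log w_j|^2\bigr)dm_j\le CM.\label{eq:d}
\end{gather}
\end{claim}

Comparisons similar to \eqref{eq:a} and \eqref{eq:b} are used for marked points of $\P^1$ in \cite{BH}.

\begin{proof}
The mass bound follows from \eqref{eq:potential}, since $d^{-j}r^{-2}\le d^{-n/4}$.

The divisor $\hat f^j_*\mathcal C$ has an equation $P(\lambda,Y)$, homogeneous in $Y$ of degree $\deg P\le Cd^{(k-1)j}$. Set $U:=d^{-kj}\log(|P|/\|Y\|^{\deg P})$. Each $U(\lambda,\cdot)$ is $Cd^{-j}\omega$-plurisubharmonic, so it is within $Cd^{-j}$ of its mean in $L^1(\P^k)$. For a smooth function $h$ on $\P^k$ of mean zero, the form $h\omega^k$ is closed, and the Poincar\'e--Lelong formula gives
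\[
\Bigl|\int h(y_j)\,dm_j\Bigr|=\Bigl|\int U\,dd^c\chi\wedge S\wedge h\omega^k\Bigr|\le Cd^{-j}r^{-2}\|h\|_\infty M .
\]
This is \eqref{eq:a}.

By the chain rule, $s_{j+\ell}(v)$ is the sum of $Df_\lambda^\ell\,s_j(v)$ and the class of $(\partial_vf_\lambda^\ell)(y_j)$. Inserted in \eqref{eq:disint}, the first term alone gives $d^{-k\ell}|\Jac f_\lambda^\ell(y_j)|^2m_j$. The second alone gives a measure of mass at most $Cd^{A\ell-j}M$. The cross term thus has mass at most $Cd^{A\ell-j/2}M$. Replacing $\lambda$ by $\lambda_0$ in the Jacobian costs $Cd^{A\ell}rM$. This proves \eqref{eq:b}.

For \eqref{eq:c}, consider the following function on $\mathcal X$, where $x=[X]$:
\[
\varphi:=\log\frac{\|\adj DF_\lambda^j(X)\|\,\|X\|^k}{\|F_\lambda^j(X)\|^k}.
\]
We use the Hilbert--Schmidt norm. The adjugate matrix has generic rank one and its rows define $H_j$, so $dd^c\varphi\ge H_j^*\omega-k\,y_j^*\omega$. The chain rule gives $\varphi\le Cj$. Let $J$ be the modulus of the Jacobian of the restriction of $f_\lambda^j$ to $\mathcal C_\lambda$. The norm of the adjugate bounds the expansion of $k$-volumes on the cone over $\mathcal C_\lambda$. Together with Euler's identity, this gives $\varphi\ge\log J$. As $y_j^*\omega^{k-1}=J^2\omega^{k-1}$ on $\mathcal C_\lambda$ and $J^2\log J\ge-1$, we get
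\[
\int_{\mathcal C_\lambda}|\varphi|\,y_j^*\omega^{k-1}\le Cj\,d^{(k-1)j}.
\]
By Stokes' formula, the left side of \eqref{eq:c} is therefore at most
\[
k\|m_j\|+d^{-kj}\int\varphi\,dd^c\chi\wedge y_j^*\omega^{k-1}\wedge S\le k\|m_j\|+Cj\,d^{-j}r^{-2}M\le CM .
\]

Only those $E_i$ on which $dy_j$ is invertible contribute to $m_j$. On such a space, which contains $T\mathcal X_\lambda$, we have $k\,H_j^*\omega\wedge y_j^*\omega^{k-1}\ge\II_j^2\,y_j^*\omega^k$. So \eqref{eq:c} bounds $\int\II_j^2dm_j$. Finally, for $s=s_j(v_i)$ we have on $\mathcal X_\lambda$ the Bochner identity
\[
dd^c|s|^2=\tfrac{\sqrt{-1}}{\pi}\nabla s\wedge\overline{\nabla s}-2|s|^2(y_j^*\omega+H_j^*\omega).
\]
Integrating it against $y_j^*\omega^{k-2}$ gives
\[
\int_{\mathcal X_\lambda}|\nabla s|^2\,y_j^*\omega^{k-1}\le C\int_{\mathcal X_\lambda}|s|^2(1+\II_j^2)\,y_j^*\omega^{k-1}.
\]
Since $w_j|\nabla\log w_j|^2\le C\sum_i|\nabla s_j(v_i)|^2$, we obtain \eqref{eq:d}.
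\end{proof}

\subsection*{Tangencies are rare}
From now on $m:=m_n$ and $y:=y_n$. Cover $\bF$ by finitely many charts with coordinates $(y,p)\in\C^k\times\C^{k-1}$, $|y|,|p|<1$. Here $y$ is a unitary chart and the hyperplane has the direction $\ker e_p$, where $e_p:=dy^k-\sum_{i<k}p^idy^i$. Let $\theta$ be a member of a fixed subordinate partition of unity, evaluated at $(y_n,H_n)$. Integrals involving $(y,p)$ are taken over the preimage of $\operatorname{supp}\theta$.

Set $\phi_\delta(z):=(\pi\delta^2)^{-k}e^{-|z|^2/\delta^2}$ and $\delta_0:=d^{-bn}$. By \eqref{eq:a},
\begin{equation}\label{eq:bounded}
\sup_{z\in\C^k}\int\phi_\delta(z-y)\,dm\le CM\quad\text{for }\delta\ge\delta_0 .
\end{equation}
Given $\delta\in[\delta_0,1]$, let $\ell$ be the largest multiple of $4$ such that $t:=d^{-\ell}\ge\delta^{1/3}$. Primes refer to the second factor of $\mathcal X\times\mathcal X$.

\begin{claim}\label{cl:tangent}
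There is $c_1\in(0,1/3)$, depending only on $k$ and $\gamma$, such that
\[
\iint_{|p-p'|\le2t}\phi_{2\delta}(y-y')\,\theta\theta'\,dm\,dm'\le C\delta^{c_1}M^2 .
\]
\end{claim}

\begin{proof}
By \eqref{eq:bounded}, we may assume that $\ell$ is large. Let $Q$ be the derivative of $p^1$ with respect to $y^1$ along $\mathcal X_\lambda$, on which $y^1,\dots,y^{k-1}$ are local coordinates almost everywhere. We treat separately the pairs with different and with close values of $Q$.

{\bfseries (a)} Consider the positive closed form of bidimension $(1,1)$
\[
\Xi:=d^{-2kn}\phi_{2\delta}(y-y')\,(dd^c|y-y'|^2)^k\wedge(dd^c|y|^2)^{k-1}\wedge S\wedge S'.
\]
It contains every $d(y^i-y'^i)$ and its conjugate as factors, so it is unchanged if $|y|^2$ is replaced by $|y'|^2$. Set
\[
\zeta:=\chi\theta,\qquad\alpha:=r^{-2}1_B\,dd^c|\lambda|^2+\chi\,(y^*\omega+H_n^*\omega).
\]
As $\chi$ and $\theta$ are non-negative, $|\nabla\chi|^2\le Cr^{-2}\chi$ and $|\nabla\theta|^2\le C\theta$. Hence $\pm dd^c(\zeta\zeta')\le C(\zeta'\alpha+\zeta\alpha')$. The form $d^{-kn}\alpha\wedge y^*\omega^{k-1}\wedge S$ has top degree on $\mathcal X$, and has mass at most $CM$ by \eqref{eq:c}. Integrating over the other factor by \eqref{eq:bounded}, we get
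\begin{equation}\label{eq:xi}
\int(\zeta'\alpha+\zeta\alpha')\wedge\Xi\le CM^2 .
\end{equation}
The function $\psi:=\log(|p-p'|^2+t^2)$ is plurisubharmonic, and $dd^c|p-p'|^2\le25t^2dd^c\psi$ where $|p-p'|\le2t$. Stokes' formula and \eqref{eq:xi} give
\[
\int_{|p-p'|\le2t}\zeta\zeta'\,dd^c|p-p'|^2\wedge\Xi\le25t^2\int\psi\,dd^c(\zeta\zeta')\wedge\Xi\le Ct^2\log(1/t)M^2 .
\]
On a product $E_i\times E'_j$ where $dy$ and $dy'$ are invertible, write $dp=P\,dy$ and $dp'=P'dy'$. There $dd^c|p-p'|^2\wedge\Xi$ and $dd^c|p'|^2\wedge\Xi$ are comparable to $|P-P'|^2$ and $|P'|^2$ times the contribution to $\phi_{2\delta}\,dm\,dm'/(\chi\chi')$. Moreover, $Q$ is the first component of $Pu_p$, where $u_p:=\partial_1+p^1\partial_k$. So $|Q-Q'|\le2|P-P'|+|p-p'||P'|$. Using \eqref{eq:xi} for the last term, we obtain
\[
\iint_{|p-p'|\le2t}|Q-Q'|^2\phi_{2\delta}(y-y')\,\theta\theta'\,dm\,dm'\le Ct^2\log(1/t)M^2 .
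\]
Thus the pairs with $|Q-Q'|>t^{1/2}$ contribute at most $Ct\log(1/t)M^2$ to the integral in the claim.

{\bfseries (b)} Set $z:=y_{n-\ell}$, so that $y=f_\lambda^\ell(z)$. By \eqref{eq:a} and \eqref{eq:b},
\begin{equation}\label{eq:law}
\bigl\|z_*m-\|m_{n-\ell}\|\,\mu_\ell\bigr\|\le Cd^{-n/8}M .
\end{equation}
Call a point of $\mathcal X$ \emph{regular} if $\sigma_\ell(z)\le d^{\eta\ell}$ and $\II_{n-\ell}\le d^{\ell/10}$. Apply \eqref{eq:law} and Lemma \ref{lem:key}(i) to the first condition. Apply \eqref{eq:b}, \eqref{eq:d} and $\rho_\ell\le\sigma_\ell^{2k}$ to the second. The irregular points then have $m$-measure at most
\[
C\bigl(K^\ell d^{-\eta\ell/(2k+2)}+d^{2k\eta\ell-\ell/5}+d^{-n/8}\bigr)M\le Ct^{\eta/(4k+4)}M,
\]
provided $\varepsilon\le\eta/(4k+4)$. By \eqref{eq:bounded}, the pairs whose first point is irregular contribute at most $Ct^{\eta/(4k+4)}M^2$.

Now fix the primed point, and consider regular points with $|p-p'|\le2t$ and $|Q-Q'|\le t^{1/2}$. The number $Q$ is the value of $e_p$ on the acceleration of any curve with velocity $u_p$ in the hypersurface $y(\mathcal X_\lambda)$. Writing this curve as an image under $f_\lambda^\ell$, we find
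\[
|Q-\kappa_{f_\lambda^\ell}(z;e_p,u_p)|\le C\|Df_\lambda^\ell(z)\|\,\|Df_\lambda^\ell(z)^{-1}\|^2\,\II_{n-\ell}\le Cd^{(3\eta-2/5)\ell}.
\]
We used that the $2$-jets of $f_\lambda^\ell$ and $f^\ell$ at $z$ differ by at most $Crd^{A\ell}$, while $\|Df^\ell(z)^{-1}\|\le1$. For the same reason, replacing $\lambda$ by $\lambda_0$ in $\kappa$ costs $Crd^{A\ell}\le\delta_0$. The chain rule gives $\|D^2f^\ell(z)\|\le C\ell\sigma_\ell(z)^2d^\ell$, so replacing $p$ by $p'$ costs $C\ell d^{4\eta\ell}t$. Consequently $z$ lies in the set
\[
E:=\bigl\{z:\ \sigma_\ell(z)\le d^{\eta\ell},\ |f^\ell(z)|\le2,\ |\kappa_{f^\ell}(z;e_{p'},u_{p'})-Q'|\le Cd^{-0.35\ell}\bigr\},
\]
which depends only on the primed point. After normalizing the flag, Lemma \ref{lem:key}(ii) shows that $(f^\ell)_*(1_E\mu_\ell)\le2^\ell d^{-\ell/16}\omega^k$. Since $|y-f^\ell(z)|\le\delta$, it follows from \eqref{eq:law} that
\begin{align*}
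\int_{z\in E}\phi_{2\delta}(y-y')\,dm&\le CM\Bigl(\int_E\phi_{3\delta}(f^\ell(z)-y')\,d\mu_\ell+\delta^{-2k}d^{-n/8}\Bigr)\\
&\le CM\bigl(2^\ell d^{-\ell/16}+\delta\bigr).
\end{align*}
We integrate over the primed point and recall that $t\le C\delta^{1/3}$. The claim follows.
\end{proof}

\subsection*{From transversality to total variation}
Let $g$ be a real Borel function of $\lambda$ with $|g|\le1$, and consider the signed measure $\nu:=y_*(g\theta m)$ on $\C^k$. No regularity of $g$ is needed, since we only integrate by parts along the fibres $\mathcal X_\lambda$.

\begin{claim}\label{cl:smooth}
For $\delta\in[\delta_0,1]$, we have $\|\nu*\phi_{\delta_0}-\nu*\phi_\delta\|_{L^2}^2\le C\delta^{c_1}M^2$.
\end{claim}

\begin{proof}
Set $\Psi(\delta):=\iint\phi_\delta(y-y')\,d\nu\,d\nu'$. Since $0\le\hat\phi_{\delta_0}-\hat\phi_\delta\le1$, Plancherel's theorem bounds the left side by $\Psi(\delta_0)-\Psi(\delta)$. It suffices to show that $|\delta\Psi'(\delta)|\le C\delta^{c_1}M^2$. We have $\delta\,\partial_\delta\phi_\delta=-2\operatorname{Re}\sum_i\partial_i(z^i\phi_\delta)$. So we must estimate
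\[
\iint(\partial_i\mathcal K)(y-y')\,gg'\theta\theta'\,dm\,dm',\qquad\mathcal K(z):=z^i\phi_\delta(z).
\]
Note that $|\mathcal K|\le C\delta\phi_{2\delta}$ and $|\nabla\mathcal K|\le C\phi_{2\delta}$. Split the integral by a smooth cutoff in $(p-p')/t$. Claim \ref{cl:tangent} handles the part where $|p-p'|\le2t$.

For the part where $|p-p'|\ge t$, use the vector fields $Z_j:=\partial_j+p^j\partial_k$ $(j<k)$, which are tangent to the hypersurfaces $y(\mathcal X_\lambda)$. By \eqref{eq:disint}, the measure induced by $m$ on $\mathcal X_\lambda$ is proportional to the Euclidean volume in $y^1,\dots,y^{k-1}$, multiplied by $w_n$ and by a fixed smooth positive function of $(y,p)$. Stokes' formula on $\mathcal X_\lambda$ therefore gives, for smooth $\Phi(y,p)$ supported in $\operatorname{supp}\theta$,
\begin{equation}\label{eq:ibp}
\Bigl|\int g\,Z_j\Phi\,dm\Bigr|\le C\int\bigl(|\Phi|+|\nabla_p\Phi|\bigr)\bigl(1+\II_n+|\nabla\log w_n|\bigr)dm .
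\end{equation}
We also have
\[
(Z_j+Z_j')[\mathcal K(y-y')]=(p^j-p'^j)\,\partial_k\mathcal K,\qquad
\partial_j\mathcal K=Z_j[\mathcal K(y-y')]-p^j\partial_k\mathcal K .
\]
Hence the cut-off version of $\partial_i\mathcal K$ is a combination of the $Z_j[\mathcal K(y-y')]$ and $Z'_j[\mathcal K(y-y')]$. Its coefficients depend only on $(p,p')$ and have $C^1$ norm $O(t^{-2})$. By \eqref{eq:ibp}, \eqref{eq:bounded} and \eqref{eq:d}, this part is at most $C\delta t^{-2}M^2\le C\delta^{1/3}M^2$.
\end{proof}

We can now finish the proof of Proposition \ref{prop:tv}. Take $b'=b'(k)>0$ much smaller than $b$, an integer $j\in[b'n/2,b'n]$, and $\delta:=d^{-j/4}$. By \eqref{eq:b},
\[
\int g\chi\,(\Theta_{n+j+1}-\Theta_{n+j})\wedge S=\sum_\theta\int(\rho_{j+1}-\rho_j)\,d\nu+O(d^{-n/8}M).
\]
Let $\tilde\theta$ be a fixed cutoff on $\C^k$ equal to $1$ on the unit ball. We may replace $\nu$ by $\tilde\theta\,(\nu*\phi_{\delta_0})$ at the cost of $C\delta_0d^{Aj}M\le Cd^{-j}M$. Write this density as $\tilde\theta\,(\nu*\phi_\delta)+R$.

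By \eqref{eq:bounded}, the first term has $C^2$ norm at most $C\delta^{-2}M$. By \eqref{eq:potential}, it contributes at most $Cd^{-j/2}M$. The second term satisfies $|R|\le CM$ by \eqref{eq:bounded}, and $\|R\|_{L^1}\le Cd^{-c_1j/8}M$ by Claim \ref{cl:smooth}. For $i\in\{j,j+1\}$, Lemma \ref{lem:key}(i) and $\rho_i\le\sigma_i^{2k}$ thus give
\begin{align*}
\int\rho_i|R|&\le CM\bigl(d^{-c_1j/16}+\mu_i\{\rho_i>d^{c_1j/16}\}\bigr)\\
&\le CM\bigl(d^{-c_1j/16}+K^jd^{-c_1j/(64k(k+1))}\bigr).
\end{align*}
We take $\varepsilon\le c_2:=c_1/(128k(k+1))$. Since $g$ is arbitrary, we have proved that
\[
\int\chi\,\bigl|(\Theta_{n+j+1}-\Theta_{n+j})\wedge S\bigr|\le Cd^{-c_2j}M .
\]
Sum this over a partition of unity $(\chi)$ on $\bB$ with bounded overlap. By the Chern--Levine--Nirenberg inequality, the numbers $M$ add up to at most $C\|S\|_{2\bB}$. Every large integer can be written as $n+j$ with $j\in[b'n/2,b'n]$. This proves Proposition \ref{prop:tv}, and with it Theorem \ref{th:ac}. \qed

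\section{Proof of Theorem \ref{th:pos}}\label{sec:pos}

Fix $\lambda$ at which \eqref{eq:theta} holds for all $n$ and \eqref{eq:ae} holds. Set $f:=f_\lambda$, with $\|F\|_\infty=1$. A tangent vector $\xi$ to $\Hol_d(\P^k)$ at $f$ is a section of $f^*T\P^k$, given by a variation $\dot F$ of the lift. Its normal velocity $s_n$ is the class of $\sum_{i<n}Df^{n-1-i}\,\xi\circ f^i$. Set
\[
I_n(\xi):=d^{-kn}\int_{\mathcal C_\lambda}|s_n|^2y_n^*\omega^{k-1},\qquad
\|\xi\|:=\max\tau^2|\xi|=\max_{\|X\|=1}\|F(X)\wedge\dot F(X)\| .
\]
The trivial vectors are the $Y\circ f-Df\,Y$, where $Y$ is a holomorphic vector field on $\P^k$. For these, $s_n$ is the class of $Y\circ f^n$, so $I_n=O(d^{-n})$. Hence they lie in the kernel of $\Theta(\lambda)$.

Suppose that the kernel also contains a non-trivial vector. By \eqref{eq:ae}, we get a non-trivial $\xi$ with
\begin{equation}\label{eq:decay}
I_n(\xi)=O(d^{-c_0n/2}).
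\end{equation}
Adding a trivial vector and rescaling, we may assume that $\|\xi\|=\Delta$ and that $\xi$ has minimal norm modulo trivial vectors. We shall show that the meromorphic vector field
\[
V:=Df^{-1}\xi
\]
is close to a holomorphic one on $G:=\{\sigma\le2K\}$, and that this contradicts minimality. On $\{\sigma\le5K\}$, Cauchy's estimates give $|V|\lesssim1$, and both $V$ and $\sigma$ have local Lipschitz constants $\lesssim\Delta$. By (C), the set $G$ is $1/\Delta$-dense.

Set $\varrho:=K^{-A_1}$, with $A_1=A_1(k)$ large. A \emph{plate} centred at $y$ is a graph $W=\{z^k=\psi(z'):|z'|<\varrho\}$ in a unitary chart centred at $y$, where $z'=(z^1,\dots,z^{k-1})$, $\psi(0)=0$, $d\psi(0)=0$ and $\|D^2\psi\|\le\varrho^{-1/2}$. We write $aW$ for its part over $|z'|<a\varrho$. Plates have the following properties.
\begin{itemize}
\item[(P1)] If $x$ is a fold, then $f$ maps a neighbourhood of $x$ in the critical set, on which $\tau\gtrsim1$, biholomorphically onto a plate centred at $f(x)$. We call it a \emph{critical plate}.
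\item[(P2)] If $x\in\frac34W$ and $\sigma(x)\le4K$, then $f(W\cap B(x,10K\varrho/\Delta))$ contains a plate centred at $f(x)$, the \emph{child} of $W$ at $x$. On that ball, $f$ is injective and $\sigma\le5K$.
\item[(P3)] Every point of $\frac12W$ is within $2/\Delta$ of $W\cap G$.
\end{itemize}
For (P1), the definition of a fold and \eqref{eq:cauchy} show that $k-1$ singular values of $Df(x)$ are $\gtrsim\Delta$. They also show that the critical set is smooth and makes an angle $\gtrsim1$ with the kernel. The implicit function theorem then applies. For (P2), $f$ is almost affine on the ball, and the image has curvature $O(K^4+K^3\varrho^{-1/2}/\Delta)$. For (P3), apply (C) to a disk tangent to $W$; this disk stays at distance $\lesssim\Delta^{-2}$ from $W$.

Critical plates have generation $1$, and the children of a plate of generation $n$ have generation $n+1$. A plate of generation $n$ is the biholomorphic image under $f^n$ of an open subset of the critical set, so it carries $s_n$. Writing $[V]$ for the normal class of $V$, we have
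\begin{equation}\label{eq:rec}
s_{n+1}(f(x))=Df(x)\bigl(s_n(x)+[V(x)]\bigr).
\end{equation}
In the situation of (P2), $Df$ expands normal lines by at least $\Delta/(5K)$.

\begin{claim}\label{cl:plate}
On a critical plate $W$, we have $|s_1+[V]|\lesssim1/\Delta$ at every $x\in\frac34W$ with $\sigma(x)\le3K$. Moreover, $|s_1|+|\nabla s_1|\lesssim1$ on $\frac14W$.
\end{claim}

\begin{proof}
Let $V_0:=\sup_{\{\sigma\le5K\}}|V|$, so that $0<V_0\lesssim1$. Suppose that $|s_n|>2V_0$ on the whole of some plate of generation $n$. By \eqref{eq:rec}, the infimum of $|s|$ is then multiplied by at least $\Delta/(10K)$ at each later generation. By (P2) and (P3), each plate has $\gtrsim d^{k-1}$ children coming from disjoint balls, and each plate has volume $\gtrsim1$. Thus, for some $c>0$ and all $j$,
\[
I_{n+j}(\xi)\ge c\,d^{-kj}\,(d^{k-1}K^{-A})^j\,\bigl(\Delta/(10K)\bigr)^{2j}\ge c\,K^{-(A+3)j}.
\]
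This contradicts \eqref{eq:decay} when $\varepsilon$ is small. So every plate of every generation contains a point where $|s|\le2V_0$.

Let $W'$ be the child of $W$ at $x$. Let $W''$ be the child of $W'$ at a point of $G$ within $2/\Delta$ of the centre. Pick a point of $W''$ where $|s_3|\le2V_0$. Its preimage in $W'$ is within $3/\Delta$ of $f(x)$, and $|s_2|\le2V_0$ there by \eqref{eq:rec}. The next preimage lies in $W$ at distance $\lesssim\Delta^{-2}$ from $x$, and there $|s_1+[V]|\lesssim1/\Delta$. By (P1) we have $|s_1|\lesssim\Delta$ on $W$, so $|\nabla s_1|\lesssim\Delta$ on $\frac78W$. The first assertion follows.

In particular, $|s_1|\lesssim1$ on $G\cap\frac34W$. By (P3) and the gradient bound, the same holds on $\frac12W$. Cauchy's estimate gives the second assertion.
\end{proof}

We combine this with (D). Take any unitary chart and $\Delta^{-0.55}\le R\le\Delta^{-0.01}$. Then some critical plate contains a graph $z^k=\psi(z')$ over $|z'|<10R$ with $|\psi|\lesssim R^2$, $|d\psi|\lesssim R$ and $|D^2\psi|\lesssim1$. Moreover, there is a holomorphic function $h(z')$ with $|\nabla h|\lesssim1$ such that, writing $V=(V',V^k)$,
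\begin{equation}\label{eq:graph}
|V^k-d\psi\cdot V'+h|\lesssim1/\Delta\quad\text{at the points of the graph where }\sigma\le3K .
\end{equation}
Comparing vectors by parallel transport, set
\[
\osc(t):=t+\sup\bigl\{|V(y)-V(\tilde y)|:y,\tilde y\in G,\ \dist(y,\tilde y)\le t\bigr\}.
\]
Comparing them in a unitary chart instead changes this by $\lesssim t$. By chaining, $\osc(K^At)\lesssim\osc(t)$ for $t\ge10/\Delta$.

\begin{claim}\label{cl:osc}
We have $\osc(t)\lesssim t^{1/3}+\Delta^{-0.1}$ for $t\le\Delta^{-0.03}$, and $\osc(\Delta^{-0.18})\lesssim\Delta^{-0.1}$.
\end{claim}

\begin{proof}
We use two ranges of $R$. If $R=\Delta^{-0.55}$, set $E:=\Delta^{-0.1}$. If $\Delta^{-0.45}\le R\le\Delta^{-0.01}$, set $E:=R+\osc(R^2)$.

Take $y,\tilde y\in G$ at distance at most $2R$, and any hyperplane through them. Write it as $\{z^k=0\}$ in a unitary chart centred at $y$. Both points can be moved by $\lesssim R^2$ to points where \eqref{eq:graph} holds, and this changes $V$ by $\lesssim E$. In the first range, this follows from the Lipschitz bounds on $V$ and $\sigma$; in the second, from (P3). Hence $|V^k(y)-V^k(\tilde y)|\lesssim E$. In other words, in a unitary chart centred at any point $y_0\in G$,
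\begin{equation}\label{eq:parallel}
\dist\bigl(V(y)-V(\tilde y),\ \C(y-\tilde y)\bigr)\lesssim E\quad\text{for }y,\tilde y\in G\cap B(y_0,R).
\end{equation}

Choose $y_1,y_2\in G$ within $2/\Delta$ of $(R/2,0,\dots,0)$ and $(0,R/2,0,\dots,0)$. By \eqref{eq:parallel}, there is $\beta\in\C$ such that $\tilde V(y):=V(y)-V(y_0)-\beta y$ satisfies $|\tilde V(y_1)|\lesssim E$, and then $|\beta|R\lesssim\osc(R)+E$. The field $\tilde V$ also satisfies \eqref{eq:parallel}. A vector close to two transverse complex lines is small, so $|\tilde V(y_2)|\lesssim E$. For every $y\in B(y_0,R)$, two of the lines $\C(y-y_i)$ make an angle bounded below. Hence $|\tilde V|\lesssim E$ on $G\cap B(y_0,R)$. We conclude that
\[
\osc(t)\lesssim(t/R)\osc(R)+E\quad\text{for }t\le R/2 .
\]

The first range gives $\osc(\Delta^{-0.65})\lesssim\Delta^{-0.1}$. The second, with $R=t^{2/3}$, gives
\[
\osc(t)\lesssim t^{1/3}\osc(t^{2/3})+t^{2/3}+\osc(t^{4/3})\quad\text{for }\Delta^{-0.65}\le t\le\Delta^{-0.03}.
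\]
At most eleven iterations of $t\mapsto t^{4/3}$ bring $t$ below $\Delta^{-0.65}$. Using $\osc(t^{2/3})\lesssim1$, we get the first assertion. It implies that $t^{1/3}\osc(t^{2/3})+t^{2/3}\lesssim\Delta^{-0.1}$ for $t\le\Delta^{-0.18}$. The same iteration then gives the second assertion.
\end{proof}

\begin{claim}\label{cl:hol}
There is a holomorphic vector field $Y$ on $\P^k$ with $|Y|\lesssim1$ and $|V-Y|\lesssim\Delta^{-0.01}$ on $G$.
\end{claim}

\begin{proof}
Extend $V|_G$ to a Borel vector field $V_1$ on $\P^k$, by transport from a nearest point of $G$. Set $R:=\Delta^{-0.09}$. In any unitary chart, a point $z=(\zeta,0,\dots,0)$ with $|\zeta|\le R$ is at distance $\lesssim R^2$ from a point of $G$ on the graph in \eqref{eq:graph}. By Claim \ref{cl:osc},
\[
|V_1^k(z)-d\psi(z')\cdot V_1'(0)+h(z')|\lesssim\osc(R^2)+R\osc(R)\lesssim\Delta^{-0.1}.
\]
The last two terms on the left are holomorphic in $\zeta$, so
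\[
\Bigl|\oint_{|\zeta|=R}V_1^k\,d\zeta\Bigr|\lesssim R\,\Delta^{-0.1}.
\]
Let $V_2$ be the convolution of $V_1$ with a smooth approximate identity on $U(k+1)$ at scale $\Delta^{-0.03}$. Then $|\nabla^2V_2|\lesssim\Delta^{0.06}$, and $|V_2-V|\lesssim\Delta^{-0.01}$ on $G$ by Claim \ref{cl:osc}. The bound on the contour integral holds in every unitary chart, so it passes to $V_2$. By Stokes' formula,
\[
\Bigl|\frac{\partial V_2^k}{\partial\bar z^1}(0)\Bigr|\lesssim\Delta^{-0.1}/R+R\,\Delta^{0.06}\lesssim\Delta^{-0.01}.
\]
So at each point, the antilinear map $\bar\partial V_2$ sends every unit vector $u$ to distance $\lesssim\Delta^{-0.01}$ from $\C u$. Take orthonormal vectors $u_1,u_2$, with approximate eigenvalues $\beta_1,\beta_2$. Testing on $u_1+u_2$ and on $u_1+\sqrt{-1}\,u_2$ gives $|\beta_1\mp\beta_2|\lesssim\Delta^{-0.01}$. Hence $|\bar\partial V_2|\lesssim\Delta^{-0.01}$.

Let $Y$ be the $L^2$ projection of $V_2$ onto the holomorphic vector fields. The elliptic estimate $\|V_2-Y\|_\infty\le C(k)\|\bar\partial V_2\|_\infty$ proves the claim.
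\end{proof}

Now set $\xi':=\xi+Y\circ f-Df\,Y=Df\,(V-Y)+Y\circ f$. By Claim \ref{cl:hol}, $|\xi'|\lesssim\Delta^{0.99}$ on $G$. In a unitary chart centred at a maximum point of $\tau^2|\xi'|$, the polynomial map $P(\zeta):=(F\wedge\dot F')(1,\zeta/\Delta)$ satisfies
\[
|P(0)|=\|\xi'\|,\qquad|P(\zeta)|\le e^{|\zeta|^2}\|\xi'\| .
\]
By (C), there is a ball $B(\zeta_0,a)$ with $|\zeta_0|\le2$ and $1\ge a\gtrsim1$ that corresponds to a subset of $G$. The logarithm of $\max_{B(\zeta_0,s)}|P|$ is convex in $\log s$. Comparing the radii $a$, $2$ and $4$, we get
\[
\|\xi'\|\le(2/a)^{52}\max_{B(\zeta_0,a)}|P|\lesssim\Delta^{0.99}.
\]
For $\varepsilon$ small, this is less than $\Delta=\|\xi\|$. This contradicts the minimality of $\xi$ and proves Theorem \ref{th:pos}. \qed

\section{Proof of Theorem \ref{th:vol}}\label{sec:vol}

The measure on $\Hol_d(\P^k)$ is the law of $f=[F]$, where the components of $F$ are independent centred complex Gaussian polynomials with covariance $\langle X,X'\rangle^d$. In a unitary chart centred at $x$, write $F(1,\zeta/\Delta)=\sum a_\alpha\zeta^\alpha$. The $a_\alpha\in\C^{k+1}$ are independent Gaussian vectors, with variances tending to $1/\alpha!$. We call $(a_\alpha)_{|\alpha|\le q}$ the \emph{$q$-jet} at $x$, and we call a quantity \emph{negligible} if it is $O(d^{-s})$ for every $s$.

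For fixed $q$, the covariances between $q$-jets at points at distance at least $K/\Delta$ are negligible, because $\cos^d(K/\Delta)\le e^{-K^2/2}$. Hence \emph{the joint law of the $q$-jets on a $K/\Delta$-separated set is at negligible total variation distance from the product law}.

By Cauchy's estimates, $\|F\|_\infty$ is at most twice the maximum of $\|F\|$ on a net of $O(d^k)$ points. So $\|F\|_\infty\le\log d$ outside an event of negligible probability. The deterministic implications below are made under this bound, and the probabilities are unconditional.

\subsection*{Condition (A)}
We have $\rho_1(x)=|\det a|^2/\|a_0\|^{2k}$, where $a$ is a standard Gaussian $k\times k$ matrix independent of $a_0$. Since $a_0\in\C^{k+1}$, the expectation of $\|a_0\|^{-2k-1}$ is finite. So $\int\|F\|^{-1}\rho_1\,\omega^k$ has bounded expectation. By Markov's inequality, the integral in (A) is at most $(\log d)^2$ with probability tending to $1$.

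\subsection*{Condition (B)}
Only $|c|\le2d^{4\gamma}$ matters. Fix $(y,e,u,c)$ in a net of mesh $d^{-2}$, which has polynomially many points. Extend $e$ and $u$ as constants in a unitary chart centred at $y$; we may assume $e=dz^k$. Let $\mathcal E(x)$ be the event that $Df(x)$ is invertible and
\[
\|a_0\|\le\log d,\quad\|Df(x)\|\le2d^\gamma\Delta,\quad\dist(f(x),y)\le1/d,\quad|\kappa_f(x;e,u)-c|\le2d^{-1/4}.
\]
It depends only on the $2$-jet at $x$. The third inequality has probability $O(d^{-2k})$. Assume the first three, and condition on the whole $2$-jet except the quadratic terms of the last component of $F$. Then $\kappa_f$ is a complex Gaussian variable with standard deviation at least a constant times $d^{-2\gamma}/\log d$. So $\mathcal E(x)$ has probability at most $d^{-2k-1/2+5\gamma}$.

Suppose that (B) fails at data whose nearest net point is $(y,e,u,c)$. By \eqref{eq:cauchy}, the $d^{k-1/4}$ points counted in (B) are $d^{-A\gamma}/\Delta$-separated, and $\mathcal E$ holds on the ball of radius $d^{-1-2\gamma}/\Delta$ about each of them. At least $d^{k-1/4-A\gamma}$ of them are $2K/\Delta$-separated.

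Fix $p\ge1$, and consider the set of $K/\Delta$-separated tuples $(x_1,\dots,x_p)$ for which every $\mathcal E(x_i)$ holds. Under our supposition, its volume is at least $c_p\,d^{(-2k-1/4-A\gamma)p}$. Its expected volume is at most $C_p\,d^{(-2k-1/2+5\gamma)p}$. We choose $\gamma$ so that $(A+5)\gamma\le1/8$. The supposition then has probability $O(d^{-p/8})$. For $p$ large, we can sum over the net.

\subsection*{Condition (C)}
Let $J(x)$ be the modulus of the determinant of the $1$-jet at $x$, seen as a square matrix of size $k+1$. This matrix has norm $O(\log d)$. So if $J(x)\ge K^{-1/2}$, its least singular value is at least $K^{-2/3}$, and then $\sigma(x)<K$. Moreover, $J$ has Lipschitz constant $O(\Delta(\log d)^{k+1})$. If (C) fails, then $J\le2K^{-1/2}$ on some disk from a fixed family of polynomially many disks of radius $1/\Delta$.

Take $q$ distinct points in such a disk, at fixed positions in the coordinate $\zeta$. The joint law of the values and first derivatives of $F(1,\zeta/\Delta)$ at these points converges to the one given by the kernel $e^{\langle\zeta,\zeta'\rangle}$, which is non-degenerate. Its density is therefore at most $C_q$ times that of independent Gaussians of a fixed larger variance. A Gaussian determinant has modulus at most $t$ with probability $O(t^2)$. So $J\le2K^{-1/2}$ at all $q$ points with probability $O(K^{-q})$. For $q$ large, we can sum over the family.

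\subsection*{Condition (D)}
Fix $q\ge20/\varepsilon$, and let $T$ be the Taylor polynomial of order $q$ of $F(1,\zeta/\Delta)$ at a point $x$. On $|\zeta|\le2/K$, it is $d^{-10}$-close to $F(1,\zeta/\Delta)$ in $C^3$. With probability $\gtrsim1$, after a unitary change of the target, the coefficients of $T$ of order at most two are $K^{-2}$-close to those of
\[
\bigl(1,\zeta^1,\dots,\zeta^{k-1},(\zeta^k)^2\bigr),
\]
and the other coefficients are bounded by $1$. The critical points of $[T]$ in $|\zeta|<1/K$ are then mapped onto a smooth hypersurface $W_T$ of bounded curvature and of volume $\gtrsim1$. By the implicit function theorem, each point of $W_T$, together with its tangent hyperplane, is within $d^{-5}$ of $(f(x'),H(x'))$ for some fold $x'$ of $f$.

Consider the pairs $(y,H)\in\bF$ such that $y$ is within $\Delta^{-1.1}/2$ of a point of $W_T$ whose tangent hyperplane is within $\Delta^{-0.55}/2$ of $H$. They form a set of volume
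\[
\gtrsim\Delta^{-2.2}\,\Delta^{-1.1(k-1)}=\Delta^{-1.1(k+1)}.
\]
The law of $T$ is invariant under $U(k+1)$, which acts transitively on $\bF$. So a given pair $(y,H)$ belongs to this set with probability $\gtrsim\Delta^{-1.1(k+1)}$.

Now let $x$ range over a $K/\Delta$-separated set of cardinality $\gtrsim\Delta^{2k}$. Since $2k-1.1(k+1)\ge0.7$, the probability that all these trials fail is negligible. Summing over a net of mesh $d^{-2}$ in $\bF$, we obtain (D). This proves Theorem \ref{th:vol}. \qed

\end{document}
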